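# Darboux transforms and the density of compact Bonnet pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every smooth Bonnet pair in Euclidean space is, near any point where its two second fundamental forms differ, a smooth limit of compact real analytic Bonnet pairs. We first prove that the iterated Darboux transforms of any one isothermic surface are dense, up to similarities, among all isothermic surfaces over a convex domain. We then construct isothermic tori on which these transforms close up without periods.

## 1. Introduction

Surfaces governed by soliton equations carry transformations which produce new examples by the integration of linear systems. Pseudospherical surfaces, the isothermic surfaces of Möbius geometry [BHPP],[Bu1] and the $L$-isothermic surfaces of Laguerre geometry [MN] are instances, and loop groups account for their common features [TU]. A single transformation is local and introduces only finitely many constants. One is therefore led to ask how much of a class is reached by iteration, and whether the surfaces so reached can be closed.

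We answer both questions for isothermic surfaces and apply the answers to Bonnet's deformation problem. A Bonnet pair consists of two noncongruent immersions in $\mathbb R^3$ with the same metric and the same mean curvature. Locally, such pairs correspond to isothermic surfaces in $S^3$ [Bi],[KPP], and so are plentiful. Compactness is a severe restriction: there are no Bonnet pairs of genus zero [LT], and further obstructions are found in [JMN]. The first compact examples are the tori of Bobenko, Hoffmann and Sageman-Furnas [BHS1]. They come from a very special class of isothermic surfaces, those with one family of planar curvature lines [Da],[BHS2]. This leaves open which of the local Bonnet pairs are compatible with compactness.

The Darboux transformation is known to be a dressing action [Bu1],[TU], and transforms at resonant parameters have been used to obtain particular isothermic tori [Be],[CLO]. For the linear Moutard equation, Ganzha [Ga] proved that iterated transforms are dense at the level of jets. The equations of isothermic surfaces are nonlinear and have both real and complex characteristics, so that their solutions need not be analytic and are not controlled by their jets.

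Our main result is that, up to an arbitrarily small smooth perturbation, tori account for all local Bonnet pairs away from the isolated points where the second fundamental forms agree. After recalling the necessary background in Sections 2 and 3, we prove in Section 4 that the iterated Darboux transforms of one isothermic surface approximate every other one over a convex domain (Theorem 1). In Section 5 we construct isothermic tori without periods whose monodromy is trivial at any finite number of parameters taken from a set dense in an interval (Theorem 2). In Section 6 the two results are combined: every isothermic surface over a convex domain is a limit of analytic isothermic tori (Theorem 3), and every suitably parametrized Bonnet pair is a limit of analytic Bonnet tori (Theorem 4). The exceptional points cannot be included.

## 2. Isothermic surfaces and Bonnet pairs

Throughout, $\Omega\subset\mathbb R^2$ is a convex open set with coordinates $(x,y)$ and a base point $p_0$. Surfaces are smooth, and limits are taken in the $C^\infty$ topology on compact sets.

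**Definition.** An immersion $f$ of $\Omega$ in $\mathbb R^3$, or in $S^3\subset\mathbb R^4$, is *isothermic* if its metric is $e^{2u}(dx^2+dy^2)$ and the form
$$\omega=e^{-2u}(f_x\,dx-f_y\,dy)$$
is closed. Equivalently, $(x,y)$ are conformal curvature line coordinates.

We recall the Möbius invariant description [Bu2]. Regard $S^3$ as the projective light cone of $V=\mathbb R^{4,1}$, and identify $\Lambda^2V$ with $\mathfrak{so}(V)$ by $(a\wedge b)v=\langle b,v\rangle a-\langle a,v\rangle b$. A conformal immersion $f$ has a null lift $F$, unique up to sign, with $\langle dF,dF\rangle=dx^2+dy^2$. It is isothermic exactly when $F_{xy}\in\mathbb RF$. In that case, with
$$\eta=F\wedge(F_x\,dx-F_y\,dy),$$
all the connections $d+t\eta$ are flat. We define $T_t$ by $T_t^{-1}dT_t=t\eta$ and $T_t(p_0)=I$. A *Darboux transform* of $f$ with parameter $m\ne0$ is a null line bundle which is parallel for $d+m\eta$ and nowhere equal to $f$.

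An *isothermic torus* is an isothermic immersion of $\mathbb R^2$ which is periodic under a lattice. For $\gamma$ in the lattice we have
$$T_t(p+\gamma)=M_\gamma(t)T_t(p),\qquad M_\gamma(t)=I+t\int_\gamma\eta+O(t^2).$$

**Definition.** An isothermic torus is *exact* if all periods of $\eta$ vanish. It is *resonant at* $m$ if $M_\gamma(m)=I$ for all $\gamma$.

Both properties are Möbius invariant and independent of $p_0$.

For a Bonnet pair $f^\pm$, the tensor $\mathrm{II}^--\mathrm{II}^+$ is trace-free and satisfies the Codazzi equations. It is thus the real part of a nonzero holomorphic quadratic differential. We call a pair $f^\pm:\Omega\to\mathbb R^3$ *normalized* if the immersions are conformal and $\mathrm{II}^--\mathrm{II}^+=4\,dx\,dy$. Every Bonnet pair can be normalized near a point where $\mathrm{II}^+\neq\mathrm{II}^-$.

Identify $\mathbb R^4$ with the quaternions $\mathbb H$, and $\mathbb R^3$ with $\operatorname{Im}\mathbb H$.

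**Proposition** ([Bi],[KPP]). *If $f:\Omega\to S^3$ is isothermic, then*
$$df^+=\bar f\omega,\qquad df^-=\omega\bar f$$
*define a normalized Bonnet pair, and all normalized pairs are of this form. If $f$ is an exact isothermic torus, then $f^\pm$ are periodic under its lattice.*

*Proof.* Suppose $f^\pm$ are conformal immersions with $df^-=f\,df^+\bar f$ for some $f:\Omega\to S^3$, and put $\theta=\bar f\,df$. Differentiating, and using that the two metrics have the same Christoffel symbols, we get
$$2\,\theta(\partial_j)\times\partial_if^+=(\mathrm{II}^--\mathrm{II}^+)_{ij}\,n^+ .$$
So the pair is a normalized Bonnet pair if and only if $\theta=(f^+_xdx-f^+_ydy)/|f^+_x|^2$. This says that $f$ is a conformal immersion and $f\,df^+=\omega$.

If $f$ is isothermic, the forms $\bar f\omega$ and $\omega\bar f$ are imaginary. They are closed because $d\bar f\wedge\omega=\omega\wedge d\bar f=0$, and the criterion applies. Conversely, given a normalized pair, lift the rotation carrying $df^+$ to $df^-$ to a map $f:\Omega\to S^3$. Then $d\omega=f\,\theta\wedge df^+=0$.

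Finally, $\eta=(f+e_0)\wedge\omega$, where $e_0$ is a unit timelike vector orthogonal to $\mathbb R^4$. The forms $df^\pm$ are the images of $f\wedge\omega$ under constant linear maps. Hence their periods vanish when those of $\eta$ do. ∎

## 3. The Darboux transformation

### 3.1 Notations: frames with spectral parameter

Write $V=\mathbb R^3\oplus\mathbb R^{1,1}$, with null vectors $v_0,v_\infty\in\mathbb R^{1,1}$ such that $\langle v_0,v_\infty\rangle=-1$. A point $c\in\mathbb R^3$ corresponds to the null line through $v_0+c+\frac12|c|^2v_\infty$. Let $\rho$ be $+1$ on $\mathbb R^3$ and $-1$ on $\mathbb R^{1,1}$. Let $\mathfrak{so}(V)=\mathfrak k\oplus\mathfrak p$ be the corresponding symmetric decomposition, and put $K=SO(3)\times SO_0(1,1)$.

For an isothermic $f:\Omega\to\mathbb R^3$, the $\mathfrak p$-valued form
$$\beta=v_\infty\wedge df+v_0\wedge\omega$$
is closed and satisfies $[\beta(\partial_x),\beta(\partial_y)]=0$. Define $\Psi_\lambda$ by $\Psi_\lambda^{-1}d\Psi_\lambda=\lambda\beta$ and $\Psi_\lambda(p_0)=I$. It is entire in $\lambda$, with $\Psi_0=I$, and it has the symmetries
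$$g(\bar\lambda)=\overline{g(\lambda)},\qquad g(-\lambda)=\rho\, g(\lambda)\rho .\tag1$$
Let $B_\lambda$ multiply $v_\infty$ by $\lambda$ and $v_0$ by $\lambda^{-1}$, fixing $\mathbb R^3$. Let $N=\exp(v_\infty\wedge f)$, which is translation by $f$. Since $\eta=\operatorname{Ad}(N)(v_0\wedge\omega)$, we have
$$T_{\lambda^2}=N(p_0)B_\lambda^{-1}\Psi_\lambda B_\lambda N^{-1}.\tag2$$

There is a unique $k:\Omega\to K$ with $ke_1=e^{-u}f_x$, $ke_2=e^{-u}f_y$ and $kv_\infty=e^uv_\infty$. It satisfies $\beta=\operatorname{Ad}(k)a$, where
$$a=a_1dx+a_2dy,\qquad a_1=(v_\infty+v_0)\wedge e_1,\quad a_2=(v_\infty-v_0)\wedge e_2 .$$
Note that $a_1,a_2$ span a Cartan subalgebra $\mathfrak a\subset\mathfrak p$ of $\mathfrak{so}(V)$. The frame $\Phi=\Psi k$ has connection form $\Phi^{-1}d\Phi=\lambda a+k^{-1}dk$.

### 3.2 Simple factors

Let $L$ be the null line corresponding to $c\in\mathbb R^3\setminus\{0\}$. The element
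$$Y_L=|c|^{-2}v_0\wedge c+\tfrac12v_\infty\wedge c\in\mathfrak p$$
acts as $1$ on $L$, as $-1$ on $\rho L$, and as $0$ on $(L\oplus\rho L)^\perp$. For $\mu>0$, the *simple factor*
$$q_{\mu,L}(\lambda)=\Big(\frac{\mu-\lambda}{\mu+\lambda}\Big)^{Y_L}$$
is a rational loop in $O(V^{\mathbb C})$ satisfying (1). Its value at $\infty$ acts on $\mathbb R^3$ as the reflection $s_c$ in $c^\perp$, and it maps $v_0\mapsto-\frac12|c|^2v_\infty$ and $v_\infty\mapsto-2|c|^{-2}v_0$. The product of an even number of such values lies in $K$.

Call a null line $L$ *admissible* for $f$ and $\mu$ if $\hat L=\Psi_\mu^{-1}L$ is nowhere equal to $\mathbb Rv_0$ or $\mathbb Rv_\infty$. The other lines lie in two smooth images of $\Omega$ in $S^3$, so almost every line is admissible. Part (a) of the next lemma is known [Bu1]; we include its short proof.

**Lemma 1.** *Let $L$ be admissible, and let $\hat L$ correspond to $c:\Omega\to\mathbb R^3\setminus\{0\}$. Put $q=q_{\mu,L}$ and $\hat q=q_{\mu,\hat L}$.*

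(a) *The map $\hat f=f+c/\mu$ is isothermic and is a Darboux transform of $f$ with parameter $\mu^2$. Moreover*
$$\hat\Psi=q\Psi\hat q^{-1},\qquad\hat\beta=\operatorname{Ad}(\hat q(\infty))\beta .$$

(b) *If $f$ is an exact isothermic torus resonant at $\mu^2$, then $\hat f$ is an exact isothermic torus with the same lattice. It is resonant at every $m\ne\mu^2$ at which $f$ is resonant.*

*Proof.* Define $\hat\Psi$ by the stated formula. Let $\ell$ span $L$ and put $\hat\ell=\Psi_\mu^{-1}\ell$. Only three blocks of $\hat\Psi$ can be singular at $\lambda=\mu$.

The blocks $\hat L\to(L\oplus\rho L)^\perp$ and $(\hat L\oplus\rho\hat L)^\perp\to\rho L$ acquire simple poles, but the corresponding blocks of $\Psi_\mu$ vanish. The block $\hat L\to\rho L$ acquires a double pole, multiplied by $\langle\Psi_\lambda\hat\ell,\ell\rangle$. This function vanishes to second order at $\mu$, because $\Psi_\lambda\hat\ell$ is null. By (1), $\hat\Psi$ is therefore entire.

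It follows that $\hat\Psi^{-1}d\hat\Psi=\lambda\operatorname{Ad}(\hat q)\beta-d\hat q\,\hat q^{-1}$ is entire. It vanishes at $0$ and grows linearly, so it equals $\lambda\hat\beta$. Expansion at $0$ and at $\infty$ gives
$$\hat\beta=\beta+\frac2\mu\,dY_{\hat L}=\operatorname{Ad}(\hat q(\infty))\beta .$$
The first expression shows that $\hat\beta=v_\infty\wedge d\hat f+v_0\wedge\hat\omega$ with $\hat\omega$ closed. The second shows that
$$d\hat f=-\tfrac12|c|^2s_c\,\omega,\qquad\hat\omega=-2|c|^{-2}s_c\,df .$$
Thus $\hat f$ is isothermic, and $\hat\omega$ is its form $\omega$. The point $\hat f$ is the line $NB_\mu^{-1}\hat L$, which is parallel for $d+\mu^2\eta$ by (2). This proves (a).

In case (b), $\Psi_\mu$ is periodic by (2), and hence so are $\hat L$ and $\hat f$. By (2) again,
$$\hat M_\gamma(\lambda^2)=Q\,M_\gamma(\lambda^2)\,Q^{-1},\qquad Q=\hat N(p_0)B_\lambda^{-1}q(\lambda)B_\lambda N(p_0)^{-1}.$$
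The loop $Q$ is holomorphic and invertible for $\lambda\neq\pm\mu$. This includes $\lambda=0$, where $\operatorname{Ad}(B_\lambda^{-1})Y_L$ has a simple pole and $\log\frac{\mu-\lambda}{\mu+\lambda}$ has a zero. Hence $\hat M_\gamma(t)=I+O(t^2)$, and the other resonances persist. ∎

## 4. Completeness: approximation by iterated Darboux transforms

Fix a compact convex set $D\subset\Omega$ with $p_0$ in its interior, and an integer $l\ge2$. Let $S_\Lambda$ be the circle $|\lambda|=\Lambda$. Derivatives along $S_\Lambda$ are taken with respect to $\arg\lambda$.

We first show that on a large circle all frames look alike. The proof combines the formal diagonalization of [DS] with integration from a different base point for each eigenvalue, as in the asymptotic theory of ordinary differential equations [BC].

**Lemma 2.** *Let $\Phi$ be the frame of an isothermic surface. For all large $\Lambda$ there is a map $h:D\times S_\Lambda\to O(V^{\mathbb C})$ satisfying* (1), *with $\|h-I\|_{C^l}=O(1/\Lambda)$, such that $\Phi h$ has connection form $\lambda a$.*

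*Proof.* We begin with a formal gauge. We claim that for each $j\ge0$ there is a map $n$ with values in $O(V^{\mathbb C})$, smooth on $\Omega$ and holomorphic in $\lambda\in\mathbb{CP}^1\setminus\{0\}$, such that $n$ satisfies (1), $n(\infty)=I$, and $\Phi n$ has connection form
$$\lambda a+\lambda^{-j}\gamma+O(\lambda^{-j-1}).$$
For $j=0$ take $n=I$. Assume the claim for $j$.

Flatness gives $[a\wedge\gamma]=0$. So the component of $\gamma$ in each root space is a multiple of the root, viewed as a nonzero complex linear form on $\mathbb R^2$. Hence there is a unique $X$, with values in the sum of the root spaces, such that $\delta=\gamma+[a,X]$ is $\mathfrak a$-valued. The gauge $\exp(\lambda^{-j-1}X)$ replaces $\gamma$ by $\delta$.

If $j$ is even, then $\delta$ takes values in $\mathfrak k\cap\mathfrak a=0$. If $j$ is odd, the $\mathfrak a$-component of the flatness equation at order $\lambda^{-j}$ gives $d\delta=0$, and the gauge $\exp(-\lambda^{-j}\int_{p_0}\delta)$ removes $\delta$. These gauges satisfy (1), and the claim follows.

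Take $j=2l+1$. Then $\Phi n$ has connection form $\lambda a+R$, where $\|R\|_{C^l(D\times S_\Lambda)}=O(\Lambda^{-2l-1})$. Put $\nabla=d+\lambda\operatorname{ad}a$ on $\operatorname{End}V^{\mathbb C}$. It remains to solve
$$\nabla h_1=-Rh_1\tag3$$
with $h_1$ close to $I$, for then $h=nh_1$ will do.

For almost every real linear form $\xi$ on $\mathbb R^2$ there is a unique point of $D$ at which $\xi$ is minimal. Convolving this function of $\xi$ with a mollifier supported in the unit disc, we obtain a smooth map $\xi\mapsto b(\xi)\in D$. Its derivatives are bounded, and
$$\xi(b(\xi))\le\min_D\xi+\operatorname{diam}D .$$
On each eigenspace of $\operatorname{ad}a$ we have $\nabla=d+\lambda\alpha$, for a complex linear form $\alpha$, possibly zero. For a form $\vartheta$ of degree $i=1,2$ with values in that eigenspace, put $b=b(\operatorname{Re}\lambda\alpha)$ and $p_s=b+s(p-b)$, and define
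$$(H\vartheta)_p=\int_0^1s^{i-1}e^{\lambda\alpha(p_s-p)}\,\iota_{p-b}\vartheta_{p_s}\,ds .$$
The homotopy formula of the Poincaré lemma, conjugated by $e^{\lambda\alpha}$, gives $\vartheta=\nabla H\vartheta+H\nabla\vartheta$ for 1-forms. By the choice of $b$, the exponential is bounded independently of $\lambda$. So $H$ has norm $O(1)$ on $C^0$ and norm $O(\Lambda^{2l})$ on $C^l(D\times S_\Lambda)$.

Consequently the equation $h_1=I-H(Rh_1)$ has a unique solution, and $\|h_1-I\|_{C^l}=O(1/\Lambda)$. Put $\vartheta=\nabla h_1+Rh_1$. The homotopy formula gives $\vartheta=H\nabla(Rh_1)$, and flatness of $\lambda a+R$ gives $\nabla(Rh_1)=-R\wedge\vartheta$. Thus $\vartheta=-H(R\wedge\vartheta)$, which forces $\vartheta=0$ for large $\Lambda$. So (3) holds.

The symmetries (1) act by $(\lambda,\alpha)\mapsto(\bar\lambda,\bar\alpha)$ and $(\lambda,\alpha)\mapsto(-\lambda,-\alpha)$. They preserve $\operatorname{Re}\lambda\alpha$ and so commute with $H$. By uniqueness, $h_1$ satisfies (1).

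Finally, let $h_1^{\mathsf T}$ be the adjoint of $h_1$ for the bilinear form of $V^{\mathbb C}$. By (3), $\nabla(h_1^{\mathsf T}h_1)=0$. Therefore $h_1(h_1^{\mathsf T}h_1)^{-1/2}$ is an orthogonal solution of (3) with the same symmetries and the same estimate. We replace $h_1$ by it. ∎

Let $\mathcal W$ be the Banach algebra of $\operatorname{End}V^{\mathbb C}$-valued functions on $S_\Lambda$ with absolutely convergent Fourier series. It contains the $C^1$ loops. By the inverse function theorem, every $W\in\mathcal W$ near $I$ has a factorization
$$W=W_+W_- .$$
Here $W_+^{\pm1}$ are holomorphic inside $S_\Lambda$, $W_-^{\pm1}$ are holomorphic outside, and $W_-(\infty)=I$. The factors depend analytically on $W$, uniformly in $\Lambda$. By Liouville's theorem, a loop has at most one factorization of this kind. In particular, the factors inherit orthogonality and the symmetries (1).

Let $\mathfrak g_-\subset\mathcal W$ be the real Lie algebra of $\mathfrak{so}(V^{\mathbb C})$-valued loops which satisfy (1) and involve only negative powers of $\lambda$.

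**Lemma 3.** *Let $J\subset(0,\Lambda)$ be an open interval. Let $\mathcal S$ be the set of loops $r(\infty)^{-1}r$, where $r$ is a product of an even number of simple factors with parameters $\mu\in J$. Then the closure of $\mathcal S$ in $\mathcal W$ contains $\exp\mathfrak g_-$.*

*Proof.* Put
$$p_{\mu,L}=q_{\mu,L}(\infty)^{-1}q_{\mu,L}=\Big(\frac{\lambda-\mu}{\lambda+\mu}\Big)^{Y_L}.$$
Conjugation by the value of a simple factor at $\infty$ permutes these loops. So $\mathcal S$ is the set of their even products. It is a group, since $p_{\mu,L}^{-1}=p_{\mu,\rho L}$. By the Trotter formulas, the elements $X\in\mathfrak g_-$ with $\exp(\mathbb RX)\subset\overline{\mathcal S}$ form a closed Lie subalgebra $\mathfrak h$.

As $j\to\infty$,
$$\big(p_{\mu+s/j,L}\,p_{\mu,L}^{-1}\big)^j\longrightarrow\exp\Big(\frac{-2s\lambda}{\lambda^2-\mu^2}Y_L\Big).$$
The $Y_L$ span $\mathfrak p$. Hence $\mathfrak h$ contains $\lambda(\lambda^2-m)^{-1}\mathfrak p$ for all $m$ in an interval. These loops are analytic in $m\in(-\Lambda^2,\Lambda^2)$. By the Hahn–Banach and identity theorems, $\mathfrak h$ contains their Taylor coefficients at $m=0$, namely $\lambda^{-2j-1}\mathfrak p$ for $j\ge0$. Since $[\mathfrak p,\mathfrak p]=\mathfrak k$, it follows that $\mathfrak h=\mathfrak g_-$. ∎

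The two lemmas lead to the first of our results.

**Theorem 1.** *Let $f_0,f:\Omega\to\mathbb R^3$ be isothermic, and let $\mathcal M\subset\mathbb R$ be dense in some open interval. Then $f$ is a limit of surfaces each of which is similar to an iterated Darboux transform of $f_0$, with pairwise distinct parameters in $\mathcal M$.*

*Proof.* Interchanging $x$ and $y$ changes the sign of $\eta$. So we may assume that $\mathcal M$ is dense in $\{\mu^2:\mu\in J\}$, for a bounded interval $J$ of positive numbers. It suffices to approximate $f$ in $C^l(D)$. After applying similarities, the frames $\Phi=\Psi k$ and $\Phi^0=\Psi^0k^0$ of $f$ and $f_0$ both equal $I$ at $p_0$.

Take $\Lambda$ large, and let $h,h^0$ be given by Lemma 2. Then $\Phi h$ and $\Phi^0h^0$ have the same connection form. With $W=h(h^0)^{-1}$ and $g=W(p_0)$, we obtain
$$g\,\Phi^0=\Phi W\quad\text{on }D\times S_\Lambda,\qquad\|W-I\|_{C^{l-1}(D,\mathcal W)}=O(1/\Lambda).$$
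Factor $g=g_+g_-$. Then $g_-\in\exp\mathfrak g_-$.

Keeping $\Lambda$ fixed, use Lemma 3 to choose an even product $r=q_{\mu_j,L_j}\cdots q_{\mu_1,L_1}$ such that $\tilde r=r(\infty)^{-1}r$ is close to $g_-$. We have
$$\tilde r\,\Phi^0=g_+^{-1}\Phi W',\qquad W'=\Phi^{-1}(g_+\tilde rg^{-1})\Phi W .\tag4$$
As $\tilde r\to g_-$, the loop $W'$ tends to $W$ in $C^{l-1}(D,\mathcal W)$. So we may require $\|W'-I\|=O(1/\Lambda)$ in that norm.

This requirement is open. We may therefore assume that the $\mu_i^2$ are distinct elements of $\mathcal M$. We may also assume, successively, that each $L_i$ is admissible for $\mu_i$ and for the surface $f_{i-1}$ obtained from $f_0$ by the preceding applications of Lemma 1. For the last surface $f_j$, that lemma gives
$$\Psi^j=r\Psi^0\hat r^{-1},\qquad\beta^j=\operatorname{Ad}(\hat r(\infty)k^0)a,$$
where $\hat r$ is a product of simple factors with the same poles as $r$. Hence
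$$\tilde r\,\Phi^0=\Big(r(\infty)^{-1}\Psi^j\,\hat r(\infty)k^0\Big)\Big((k^0)^{-1}\hat r(\infty)^{-1}\hat r\,k^0\Big).$$
The first factor is entire. The second is holomorphic and invertible outside $S_\Lambda$, and it equals $I$ at $\infty$. By (4) and uniqueness of the factorization, the first factor is $g_+^{-1}\Phi W'_+$. Evaluating at $\lambda=0$ yields
$$\operatorname{Ad}(r(\infty)^{-1})\beta^j=\operatorname{Ad}\big(g_+(0)^{-1}\,k\,W'_+(0)\big)a=\beta+O(1/\Lambda)\quad\text{in }C^{l-1}(D).$$
Since $r(\infty)\in K$, the left side is the form $\beta$ of a surface similar to $f_j$. After a translation, this surface is within $O(1/\Lambda)$ of $f$ in $C^l(D)$. ∎

## 5. Periodicity: construction of resonant tori

Our tori are obtained by bending a planar isothermic surface along its parameter lines. Surfaces of this kind go back to Darboux [Da]. We take from [BHS1],[BHS2] the use of a rhombic lattice and of a free function to close them; see also [CPS] for spherical curvature lines. What we need in addition is control of the monodromy at many values of $t$ at once.

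### 5.1 A planar surface from Lamé's equation

Let $\wp,\zeta,\sigma$ be the Weierstrass functions of the lattice generated by $\pi$ and $\pi/2+id$, with $d>0$. This lattice is invariant under conjugation. By Hermite's formula [WW, Ch. XXIII], the equation $\chi''=(2\wp+\wp(\tau))\chi$ has the solutions
$$\chi_\pm(z)=\frac{\sigma(z\pm\tau)}{\sigma(z)}\,e^{\mp\zeta(\tau)z}.$$
They have reciprocal multipliers under the lattice. The multiplier of $\chi_+$ under $z\mapsto z+\pi$ is $\exp(-\pi\theta_1'(\tau)/\theta_1(\tau))$, where
$$\theta_1(\tau)=\text{const}\cdot\sin\tau\prod_{j\ge1}(1-\nu^je^{2i\tau})(1-\nu^je^{-2i\tau}),\qquad\nu=-e^{-2d}.$$
For $\tau=iv$ with $0<v<d$, the value $\wp(\tau)$ is real and the multiplier is $e^{i\pi\kappa}$, with $\kappa=\frac{d}{dv}\log\theta_1(iv)$ real. Put $e^{-2v}=e^{-d}s$. Uniformly for $s\in[\frac12,2]$, the product gives
$$\kappa=1+2e^{-d}(s+s^{-1})+O(e^{-2d}).$$
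For large $d$, the minimum of $\kappa$ over this interval is attained in the interior. Its value $1+4e^{-d}+O(e^{-2d})$ is continuous in $d$. We fix $d$ so that this value is rational and not an integer. Let $\tau$ be the minimizing point, and put $E=\wp(\tau)$.

The multiplier is not $\pm1$, so $2\tau$ is not a lattice point and $\wp'(\tau)\ne0$. Thus, for real $t$ near $0$, the equation
$$\chi''=(2\wp+E+t/2)\chi\tag5$$
has distinct multipliers $e^{\pm i\pi\kappa(t)}$. The function $\kappa(t)$ is real, analytic and nonconstant, with $\kappa(0)\in\mathbb Q$ and $\kappa'(0)=0$. Choose $\varpi\in\pi\mathbb N$ with $\varpi\kappa(0)\in2\pi\mathbb Z$. The monodromy of (5) over $\varpi$ is then $I+O(t^2)$. It has finite order for all $t$ in a set $\mathcal M$ which is dense in an interval $(0,\varepsilon)$.

Now write $V=V_0\oplus\mathbb Re$. Here $e$ is a unit spacelike vector, and $V_0$ is the space of Hermitian $2\times2$ matrices with $\langle X,X\rangle=-\det X$. Let $\psi$ be a column of two solutions of (5) for $t=0$, with $\det(\psi,\psi')=1$. On the strip $z=x+iw$, $0<w<d$, which contains no poles, put
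$$P=\psi\psi^\dagger .$$
Then $P$ is null and $\varpi$-periodic, and
$$\langle dP,dP\rangle=dx^2+dw^2,\qquad P_{xw}=-4(\operatorname{Im}\wp)P .$$
So $P$ is the lift of an isothermic surface lying in a 2-sphere. Denote its form $\eta$ by $\eta^0$, and its maps $T_t$ by $T^0_t$.

A direct computation shows that $\eta^0$ fixes no more data than $\psi$: it annihilates $e$ and acts on $V_0$ by
$$X\mapsto AX\,dz+XA^\dagger d\bar z,\qquad A\varphi=\tfrac12\det(\psi,\varphi)\psi .$$
The substitution $\chi=\det(\psi,\varphi)$ turns $\varphi'+tA\varphi=0$ into (5). Hence the monodromy of $T_t^0$ over $\varpi$ is also $I+O(t^2)$, and it has finite order for $t\in\mathcal M$.

**Lemma 4.** *There is a real analytic map $S:(0,d)\to V_0$ such that $\langle S(w),P(x+iw)\rangle=1$ for all $x$.*

*Proof.* Equation (5) is invariant under conjugation. So the entries of $P(x+iw)$ span all products $\chi(x+iw)\tilde\chi(x-iw)$ of two solutions for $t=0$. Among them are
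$$u_\pm(x)=\chi_\pm(x+iw)\chi_\mp(x-iw).$$
These are elliptic functions of $x$, with at most simple poles at $\pm iw$. As $2iw$ is not a lattice point, such functions form a space of dimension two.

The zeros of $\chi_+/\chi_-$ form a single coset of the lattice, so $u_+/u_-$ is not constant. The constant function $1$ is therefore a combination of $u_+$ and $u_-$, with coefficients analytic in $w$. This gives a complex $S(w)$. Since $P$ is real, the real part of $S(w)$ has the required property. ∎

### 5.2 Bending

Let $y\mapsto(w(y),s(y))$ be a curve of unit speed in $(0,d)\times\mathbb R$. Define $R$ and $F$ by
$$R^{-1}dR=e\wedge S(w)\,ds,\quad R(0)=I,\qquad F(x,y)=R(y)P(x+iw(y)).$$
By Lemma 4,
$$F_x=RP_x,\qquad F_y=R(w'P_w+s'e),\qquad F_{xy}=w'RP_{xw}\in\mathbb RF .$$
So $F$ is the lift of an isothermic surface, with $\eta=\operatorname{Ad}(R)(\eta^0+e\wedge P\,ds)$.

The vector $S_t=T_t^0(S+tP)$ depends only on $w$ and $t$. Indeed,
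$$\partial_xS_t=t\,T^0_t\big(P_x+(P\wedge P_x)S\big)=0,$$
because $\langle S,P\rangle=1$ and $\langle S,P_x\rangle=0$. Define $R_t(y)$ by
$$R_t^{-1}dR_t=e\wedge S_t(w)\,ds,\qquad R_t(0)=I,$$
so that $R_0=R$. Both $T_tR$ and $R_tT^0_t$ have connection form $t\eta^0+e\wedge(S+tP)\,ds$. Up to a constant left factor, we therefore have
$$T_t(x,y)=R_t(y)\,T^0_t(x+iw(y))\,R(y)^{-1}.\tag6$$
Thus the monodromy in $x$ is that of $T_t^0$. If $w$ and $s'$ have period $y_1$ and $R(y_1)=I$, the monodromy in $y$ is $R_t(y_1)$.

The next lemma is a form of Chow's theorem for immersed curves. Fix $w_0\in(0,d)$.

**Lemma 5.** *Let $Z$ be a smooth map from $(0,d)$ to the Lie algebra of a Lie group. Then the line $y\mapsto(w_0,y)$ is a limit of real analytic unit speed curves $(w,s)$, with $w$ and $s'$ periodic, along which $Z(w)\,ds$ has trivial holonomy over one period.*

*Proof.* Let $G$ be the connected Lie group whose Lie algebra is generated by the $Z(w)$, and let $j=\dim G$. All holonomies lie in $G$. There are $w_1,\dots,w_j$ such that
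$$\Theta(c)=\exp(c_1Z(w_1))\cdots\exp(c_jZ(w_j))$$
is a local diffeomorphism at some $c^0\in\mathbb R^j$. This is the induction of [Kr]: a submanifold of dimension less than $j$ cannot be tangent to all the left-invariant fields $Z(w)$, so a further factor raises the rank. After a perturbation, the $c^0_i$ are nonzero and $w_0,\dots,w_j$ are distinct.

Fix $y_0>0$. For $c$ in a small closed ball about $c^0$, consider the following polygon with edges parallel to the axes.

1. It runs from $(w_0,-y_0-1)$ to $(w_0,y_0+1)$, and back.
2. It visits $w=w_1,\dots,w_j$ in turn, increasing $s$ by $c_i$ at $w_i$.
3. It visits $w=w_j,\dots,w_1$ in turn, decreasing $s$ by $c_i^0$ at $w_i$, and returns to $w=w_0$.

The holonomy of this polygon is $\Theta(c)\Theta(c^0)^{-1}$. As a function of $c$, it is a diffeomorphism onto a neighbourhood of the identity.

Traverse all edges in equal times, and write the velocity as $\varrho_c(\cos\phi,\sin\phi)$. Here $\varrho_c$ and $\phi$ are real step functions on the parameter circle. The function $\varrho_c$ is positive and continuous in $c$, and $\phi$ is independent of $c$. Convolve both with the heat kernel at time $\delta$, and then subtract from the first component of the velocity its mean value. Integrate, placing the midpoint of the first edge at $(w_0,0)$.

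For small $\delta$ we obtain analytic immersed curves in $(0,d)\times\mathbb R$, with periodic $w$ and periodic velocity, which depend continuously on $c$. As $\delta\to0$, their velocities converge in $L^1$, uniformly in $c$, and smoothly on the interior of the first edge. The holonomies therefore converge uniformly to $\Theta(c)\Theta(c^0)^{-1}$. By Brouwer's theorem, for every small $\delta$ some $c$ gives trivial holonomy.

Parametrized by arc length, these curves converge to the given line on $[-y_0,y_0]$. Since $y_0$ is arbitrary, the lemma follows. ∎

Let $f_0$ be the isothermic surface obtained from the line $(w_0,y)$. Given $m_1,\dots,m_j\in\mathcal M$, apply Lemma 5 to
$$Z(w)=\big(e\wedge S_t(w)\bmod t^2,\ \ e\wedge S_{m_1}(w),\ \dots,\ e\wedge S_{m_j}(w)\big).$$
The first entry is a matrix over $\mathbb R[t]/(t^2)$. For the resulting curves we have $R_t(y_1)=I+O(t^2)$ and $R_{m_i}(y_1)=I$, where $y_1$ is the period. The corresponding surfaces are analytic and doubly periodic, and they converge to $f_0$. Replace $\varpi$ by a multiple which makes the finite order monodromies at $m_1,\dots,m_j$ trivial. Formula (6) then establishes the following.

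**Theorem 2.** *There are an isothermic immersion $f_0:\mathbb R^2\to S^3$ and a set $\mathcal M$, dense in an interval $(0,\varepsilon)$, with the following property. For every finite subset of $\mathcal M$, the surface $f_0$ is a limit of real analytic exact isothermic tori which are resonant at each element of that subset.*

## 6. Superposition and compact Bonnet pairs

We now apply the transforms of Section 4 to the tori of Section 5. The parameters are chosen first, and the torus afterwards.

**Theorem 3.** *Every isothermic immersion $f:\Omega\to S^3$ of a convex domain is a limit of real analytic exact isothermic tori.*

*Proof.* Let $f_0$ and $\mathcal M$ be as in Theorem 2. Project stereographically from a point outside $f(\Omega)\cup f_0(\mathbb R^2)$, and fix $D$ and $l$ as in Section 4. The proof of Theorem 1 provides data $(\mu_i,L_i)$, $i=1,\dots,j$, with distinct $\mu_i^2\in\mathcal M$. Applied by Lemma 1 to a similar copy of $f_0$, they give a surface which, after a similarity, is as close to $f$ in $C^l(D)$ as we wish. We rename that copy $f_0$.

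Over $D$, admissibility is an open condition. The iterated transform depends continuously on the initial surface and on the lines $L_i$, since each $\Psi$ is found by integration along segments issuing from $p_0$.

By Theorem 2, there is an analytic exact torus $\tilde f_0$, resonant at $\mu_1^2,\dots,\mu_j^2$, which is arbitrarily close to $f_0$ on $D$. After a small Möbius transformation it avoids the point at infinity. Choose successively lines $\tilde L_i$, close to $L_i$, which are admissible over all of $\mathbb R^2$. The resulting transforms $\tilde f_1,\dots,\tilde f_j$ are analytic immersions of $\mathbb R^2$.

By Lemma 1(b) and induction, $\tilde f_i$ is an exact isothermic torus resonant at $\mu_{i+1}^2,\dots,\mu_j^2$. So $\tilde f_j$ is an exact isothermic torus, and a similar copy of it is close to $f$ in $C^l(D)$. Exhausting $\Omega$ and letting $l\to\infty$ completes the proof. ∎

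**Theorem 4 (Density Theorem).** *Let $f^\pm:\Omega\to\mathbb R^3$ be a smooth normalized Bonnet pair on a convex domain. Then there are lattices $\mathcal L_n\subset\mathbb R^2$ and real analytic Bonnet pairs*
$$f_n^\pm:\mathbb R^2/\mathcal L_n\to\mathbb R^3$$
*such that $f_n^+\to f^+$ and $f_n^-\to f^-$ smoothly on compact subsets of $\Omega$.*

*Proof.* By the Proposition, the pair comes from an isothermic immersion $f:\Omega\to S^3$. Let $f_n\to f$ be the tori of Theorem 3. Let $f_n^\pm$ be the normalized Bonnet pair of $f_n$, with $f_n^\pm(p_0)=f^\pm(p_0)$. These immersions are analytic, and they are periodic because $f_n$ is exact. Their differentials $\bar f_n\omega_n$ and $\omega_n\bar f_n$ converge to $df^+$ and $df^-$. ∎

**Corollary.** *Let $f^\pm$ be a smooth Bonnet pair on a connected surface. Some neighbourhood of a point $p$ is a smooth limit of pieces of Bonnet pairs of tori if and only if $\mathrm{II}^+\ne\mathrm{II}^-$ at $p$.*

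*Proof.* If the two forms differ at $p$, normalize the pair on a disc about $p$ and apply Theorem 4.

Otherwise $p$ is an isolated zero of a holomorphic quadratic differential, so the eigendirections of $\mathrm{II}^--\mathrm{II}^+$ have nonzero index about $p$. A pair which is $C^2$-close to $f^\pm$ near $p$ must then also have a point where its second fundamental forms agree. This cannot happen on a torus, where a nonzero holomorphic quadratic differential has no zeros. ∎

**Remark.** Theorem 4 applies to any two distinct members of the associated family of a minimal or constant mean curvature surface with constant nonzero Hopf differential on a convex domain. For example, arbitrarily large pieces of the helicoid and of the universal cover of the catenoid are approximated simultaneously by the two members of a compact Bonnet pair. We do not claim that the approximating tori are embedded or have constant mean curvature.

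**Remark.** For a surface in $\mathbb R^3$, the form $\omega$ is the differential of the Christoffel transform, and it is a component of $\eta$. Theorem 3 thus also shows that every Christoffel pair over a convex domain is a limit of Christoffel pairs of analytic tori.
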